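\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bS}{\mathbb{S}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fJ}{\mathfrak{J}}
\newcommand{\wO}{\widetilde{\Omega}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\TMF}{\mathit{TMF}}
\newcommand{\TAF}{\mathit{TAF}}
\newcommand{\Sh}{\mathit{Sh}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
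\DeclareMathOperator{\Der}{Der}

\begin{document}
\title{On finite presentations of $K(n)$-local $E_\infty$-rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $K(n)$-localization of an even, weakly periodic, Landweber exact $E_\infty$-ring is a retract of a finite $E_\infty$-cell complex whenever its locus of height $n$ is a smooth variety. This carries to all heights a finiteness phenomenon found by Hopkins at height one. Using a power operation that lowers $p$-adic valuations, we replace countably many relations by a single one, and then control the higher relations with Rezk's Koszul resolution. It follows that $K(2)$-local $\tmf$ and all higher real $K$-theories have finite $E_\infty$-cell structures, and that the topological automorphic forms of compact Shimura varieties of neat level are finitely presented at every positive height.
\end{abstract}

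\maketitle

\section{Introduction}\label{sec:intro}

The structured ring spectra of chromatic homotopy theory are usually given to us as limits, either as homotopy fixed points or as sections of a sheaf. At height one there is a second description, by generators and relations. Hopkins showed that $K(1)$-locally, at the prime $2$, both $KO$ and $\tmf$ are obtained from the sphere by attaching two $E_\infty$-cells \cite{Hop14}, and Laures developed this point of view for $\tmf$ and for spin bordism \cite{Lau03,Lau04}. As rings, the $K$-theories of $KO$ and $\tmf$ need infinitely many generators and relations, but power operations produce them all from one generator and one relation. Szymik showed that the first of Hopkins' cells has a counterpart which maps to $K(2)$-local $\tmf$ \cite{Szy13}. Whether $K(2)$-local $\tmf$ and its analogues at greater heights have finite presentations has, to our knowledge, remained open. The arguments at height one rest on explicit calculations with functions on $\bZ_p^\times$ and with $p$-adic modular forms. Here we answer the question by a method that works at all heights and primes.

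Fix a prime $p$ and an integer $n\geq 1$. An \emph{algebra} is a $K(n)$-local $E_\infty$-ring. We write $\bS$ for the $K(n)$-local sphere and $\bP(X)$ for the free algebra on $X$. To \emph{attach a cell} is to form a pushout of algebras along the augmentation $\bP(S^j)\to\bS$, for some $j\in\bZ$. A \emph{finite cell algebra} is obtained from $\bS$ by attaching finitely many cells. An algebra is \emph{finitely presented} if it is a retract of a finite cell algebra.

\begin{thmA}\label{thm:main}
Let $R$ be an even, weakly periodic, Landweber exact $E_\infty$-ring. Let $\Lambda=v_n^{-1}\pi_0R/(p,v_1,\dots,v_{n-1})$ be the coordinate ring of the locus where its formal group has height $n$. If $\Lambda$ is smooth over an algebraic extension of $\bF_p$, then $L_{K(n)}R$ is finitely presented. If, in addition, all finitely generated projective $\Lambda$-modules are stably free, then $L_{K(n)}R$ is a finite cell algebra.
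\end{thmA}

Nothing is assumed about the $E_\infty$-structure of $R$ beyond its existence, and $\Lambda$ may have any dimension. In dimension zero we can also allow finite automorphism groups, and no retract is needed:

\begin{thmA}\label{thm:tmf}
At every prime, $L_{K(2)}\tmf$ is a finite cell algebra. So is $E_n^{hH}$, for every $n$ and every finite subgroup $H$ of the extended Morava stabilizer group.
\end{thmA}

For connective $E_\infty$-rings, finiteness is decided by $\pi_0$ and the cotangent complex \cite[Thm.~7.4.3.18]{HA}, and our proof divides in the same way. The part concerning $\pi_0$ is the less expected one. The Morava $K$-theory of $R$ is an infinite Galois extension of $\Lambda$, and we have to describe it by finitely many relations which are defined over the sphere. Mathew, Naumann and Noel \cite[\S2]{MNN15} proved May's nilpotence conjecture with an operation of Rezk which removes one factor of $p$ from its argument. We use this mechanism, in the form given to it by Carmeli, Schlank and Yanovski \cite{CSY22}, to encode countably many equations in the $p$-adic expansion of one element (Lemma~\ref{lem:one}).

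The paper is arranged as follows. In Section~\ref{sec:proof} we deduce Theorem~\ref{thm:main} from three propositions. The first provides generators and relations, and is proved in Section~\ref{sec:relations} with the help of the cofreeness theorem of Burklund, Schlank and Yuan and of Rezk. The other two concern higher relations, and are proved in Section~\ref{sec:cells}. Section~\ref{sec:apps} treats:
\begin{enumerate}
\item The finite presentation of topological automorphic forms at each height (Corollary~\ref{cor:taf}).
\item Descent along finite Galois extensions (Proposition~\ref{prop:galois}), which gives Theorem~\ref{thm:tmf}.
\item Examples showing that ``smooth'' cannot be weakened to ``regular'' (Proposition~\ref{prop:countable}).
\end{enumerate}
Appendix~\ref{sec:descent} collects the facts about free actions of the stabilizer group that we use throughout.

\section{The proof of Theorem~\ref{thm:main}}\label{sec:proof}

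We write $\otimes$ for the $K(n)$-local smash product. Let $E=E_n$ be the Lubin--Tate theory of the Honda formal group $\Gamma$ over $\kappa=\bF_{p^n}$. Let $\fm\subset E_0$ be the maximal ideal, let $K=E/\fm$, and let $G$ be the extended Morava stabilizer group, which acts on $E$ by $E_\infty$-maps \cite{GH04}. Homology is always completed, so $E_*X=\pi_*(E\otimes X)$. If $K_*X$ is even, then $E_*X$ is even, $E_0X$ is pro-free (the $\fm$-adic completion of a free module), and $E_0X/\fm=K_0X$ \cite[Prop.~8.4]{HS99}.

\begin{defn}
An algebra $C$ is \emph{flat} if $K_*C$ is even and $G$ acts freely on the geometric points of $\Spec K_0C$. It is \emph{formally smooth} if it is flat and the cotangent complex of $K_0C$ over $\kappa$ is a projective module in degree zero.
\end{defn}

An algebra with even $K$-homology which receives a map from a flat algebra is flat. For flat $C$ we have $\pi_*C=(E_*C)^G$, and $\pi_0C\to(K_0C)^G$ is onto (Lemma~\ref{lem:descent}).

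If $R$ is as in Theorem~\ref{thm:main}, then Landweber exactness shows that $K_*R$ is even and that $K_0R$ classifies isomorphisms between $\Gamma$ and the formal group of $R$. Thus $\Spec K_0R$ is a pro-\'etale $G$-torsor over $\Spec\Lambda$. So Theorem~\ref{thm:main} is the case $B=L_{K(n)}R$ of the following statement.

\begin{thm}\label{thm:flat}
Let $B$ be a flat algebra such that $\Lambda=(K_0B)^G$ is smooth over an algebraic extension $k$ of $\bF_p$. Then $B$ is finitely presented. It is a finite cell algebra if all finitely generated projective $\Lambda$-modules are stably free.
\end{thm}

For $C$ flat and $\Sigma\subset\pi_0C$, let $(\Sigma)$ be the smallest closed ideal of $E_0C$ which contains $\Sigma$ and is stable under the power operations $\theta_w$ recalled in Section~\ref{sec:relations}. Call a map $C\to B$ of flat algebras a \emph{presentation} if $E_0C\to E_0B$ is onto and its kernel is $(\Sigma)$ for a \emph{finite} set $\Sigma\subset\pi_0C$.

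\begin{prop}\label{prop:presentation}
Let $B$ be as in Theorem~\ref{thm:flat}. There are a finite sum $X$ of even spheres and an element $c\in\pi_0\bP(X)$ such that $C=\bP(X)[c^{-1}]$ is formally smooth and admits a presentation $C\to B$.
\end{prop}

Next let $C\to B$ be a map with $C$ formally smooth and $B$ flat. Let $\wO_B(C)$ be the completed module of indecomposables of the augmented $E_0B$-algebra $E_0(B\otimes C)$. Equivalently, it is the completed base change to $E_0B$ of the differentials of $E_0C$ over $E_0$. It is pro-free, with reduction $K_0B\otimes_{K_0C}\Omega_{K_0C/\kappa}$. Put
\[
\Omega_B(C)=\wO_B(C)^G .
\]
Power operations make this a module over a ring $\Delta_B\supset\pi_0B$, which we describe in Section~\ref{sec:cells}. If $P$ is a finitely generated projective $\pi_0B$-module, let $B\{P\}$ be the free $B$-algebra on the corresponding $B$-module spectrum. For any augmentation of $B\{P\}$, the invariants in the completed indecomposables of $E_0(B\{P\})$ over $E_0B$ are $\Delta_B\otimes_{\pi_0B}P$. In particular
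\begin{equation}\label{eq:free}
\Omega_B\big(\bP(X)[c^{-1}]\big)\cong\Delta_B\otimes_{\pi_0B}\pi_0(B\otimes X).
\end{equation}

\begin{prop}\label{prop:koszul}
Let $B$ be formally smooth, with $\Omega_{K_0B/\kappa}$ finitely generated. There are finitely generated projective $\pi_0B$-modules $P_0,\dots,P_n$ such that, for every map from $B$ to a flat algebra $B'$, there is an exact sequence of $\Delta_{B'}$-modules
\[
0\to\Delta_{B'}\otimes_{\pi_0B}P_n\to\dots\to\Delta_{B'}\otimes_{\pi_0B}P_0\to\Omega_{B'}(B)\to0 .
\]
\end{prop}

\begin{prop}\label{prop:cells}
Let $C\to B$ be a presentation, with $C$ and $B$ formally smooth. Suppose that the kernel of $\Omega_B(C)\to\Omega_B(B)$ has a finite resolution by finitely generated projective $\Delta_B$-modules, whose Euler characteristic is zero in the reduced projective class group of $\Delta_B$. Then $B$ is obtained from $C$ by attaching finitely many cells.
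\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
The ring $K_0B$ is ind-\'etale over $\Lambda$, so Proposition~\ref{prop:koszul} applies to $B$. Take $C\to B$ as in Proposition~\ref{prop:presentation}. Then $C$ is a finite cell algebra, because inverting $c$ amounts to adjoining a free generator $z$ and killing $zc-1$. In the reduced projective class group of $\pi_0B$, consider the following analogue of Wall's finiteness obstruction:
\[
\chi=[\pi_0(B\otimes X)]-\sum_{r=0}^n(-1)^r[P_r].
\]
Represent $\chi$ by a projective module $P$, with $P\oplus P'\cong(\pi_0B)^l$. Put
\[
B'=B\{P\},\qquad C'=C\otimes\bP\big((S^0)^{\oplus l}\big).
\]
The algebra $B'$ is a retract of $B\{P\oplus P'\}$, so it is formally smooth. The composite $C'\to B\{P\oplus P'\}\to B'$ is a presentation: as relations we take those of $C\to B$, together with lifts of finitely many generators of $P'$.

Since $K_0B'$ is a retract of a polynomial ring over $K_0B$, the transitivity sequence for differentials and Lemma~\ref{lem:descent} give an exact sequence
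\[
0\to\Omega_{B'}(B)\to\Omega_{B'}(B')\to\Delta_{B'}\otimes_{\pi_0B}P\to0 .
\]
By \eqref{eq:free} and Proposition~\ref{prop:koszul}, the kernel of the surjection $\Omega_{B'}(C')\to\Omega_{B'}(B')$ therefore has a finite resolution by finitely generated projectives. Its reduced Euler characteristic is the image of $\chi-[P]=0$. Proposition~\ref{prop:cells} shows that $B'$ is a finite cell algebra, and $B$ is a retract of $B'$.

The surjection $\pi_0B\to\Lambda$ has its kernel in the Jacobson radical. So if finitely generated projective $\Lambda$-modules are stably free, the same holds over $\pi_0B$. Then $\chi=0$, and we can take $P=0$ and $B'=B$.
\end{proof}

\section{Generators and relations in Morava $E$-theory}\label{sec:relations}

To prove Proposition~\ref{prop:presentation} we need some facts about power operations, for which we refer to \cite{Str98,Rez09,BF15}.

If $S$ is $\pi_0$ of a $K(n)$-local $E_\infty$-$E$-algebra, then $S$ is an algebra over Rezk's monad $\bT$. This structure is generated by the $E_0$-algebra structure and by operations $\theta_w\colon S\to S$, which depend linearly on an element $w$ of the finite free module $W=E_0(B\Sigma_p)$. The $\theta_w$ are the components of the total power operation
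\[
\Theta\colon S\to S\otimes_{E_0}E^0(B\Sigma_p).
\]
The map $\Theta$ is multiplicative and $\fm$-adically continuous, and $\Theta(a+b)-\Theta(a)-\Theta(b)$ is a universal polynomial in $a$ and $b$ which is divisible by $ab$. When $S=E_0C$, we have $g\,\theta_w(a)=\theta_{gw}(ga)$ for $g\in G$. Hence each ideal $(\Sigma)$ is $G$-stable, and $\Theta$ passes to $E_0C/(\Sigma)$.

The ring $E_0\bP(S^{2j})$ is the completed free $\bT$-algebra on one generator. It is a completed polynomial ring on countably many variables. The ideal $(\Sigma)$ is the closed ideal generated by the images of the augmentation ideal of $E_0\bP(S^0)$ under the maps classifying the elements of $\Sigma$.

For an algebraically closed field $L\supset\kappa$, let $E(L)$ be the Lubin--Tate theory of $\Gamma$ over $L$.

\begin{thm}[Burklund--Schlank--Yuan {\cite[\S3]{BSY22}}, Rezk \cite{Rez26}]\label{thm:cofree}
If $S$ is a $\bT$-algebra, then every map of $E_0$-algebras $\varphi\colon S\to L$ lifts uniquely to a map of $\bT$-algebras $\widetilde\varphi\colon S\to\pi_0E(L)$.
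\end{thm}

We also need one operation that is defined over the sphere. By \cite[\S4.3]{CSY22}, $\pi_0$ of every algebra carries a natural operation $\delta$ with
\[
\delta(0)=0,\qquad\delta(a+b)=\delta(a)+\delta(b)+\frac{a^p+b^p-(a+b)^p}{p}.
\]
On $E$-algebras it is a sum of operations of weights $1$ and $p$, so it commutes with maps of $\bT$-algebras. The addition formula gives
\begin{equation}\label{eq:delta}
\delta(p^ma)=p^m\delta(a)+(p^{m-1}-p^{mp-1})a^p\qquad(m\geq1),
\end{equation}
which is the counterpart of the identity used in \cite[\S2]{MNN15}.

\begin{lemma}\label{lem:one}
Let $C$ be a flat algebra, let $a_0,a_1,\ldots\in\pi_0C$, and put
\[
f=\sum_{i,j\geq0}p^{\,2^i(2j+1)}\,\big(\delta^ja_i\big)^{2^{i+2}}\in\pi_0C .
\]
A map of $\bT$-algebras $E_0C\to\pi_0E(L)$ sends $f$ to zero if and only if it sends every $a_i$ to zero.
\end{lemma}

\begin{proof}
The numbers $e(i,j)=2^i(2j+1)$ run through each positive integer once. So the sum converges in $E_0C$, and its value is invariant. If all the $a_i$ map to zero, then so does $f$.

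For the converse, replace all elements by their images in $\pi_0E(L)$. There $p$ generates a prime ideal; let $v$ be the associated valuation. By \eqref{eq:delta}, $v(\delta a)=v(a)-1$ whenever $0<v(a)<\infty$. Indices $i$ with $a_i=0$ contribute nothing to $f$. For the others put $m_i=v(a_i)$. The term of $f$ indexed by $(i,j)$ has valuation
\[
\begin{cases}
e(i,j)+2^{i+2}(m_i-j)>e(i,m_i)&\text{if }j<m_i,\\
e(i,m_i)&\text{if }j=m_i,\\
\text{at least }e(i,j)>e(i,m_i)&\text{if }j>m_i.
\end{cases}
\]
The numbers $e(i,m_i)$ are distinct. So if some $a_i$ is nonzero, then exactly one term has the least valuation, and $f\neq0$.
\end{proof}

The next lemma supplies a flat finite cell algebra to start from.

\begin{lemma}\label{lem:base}
Let $X$ be a finite sum of even spheres. Let $u_i\in\pi_2\bP(X)$ and $u_i'\in\pi_{-2}\bP(X)$ be finitely many classes, and put $c=\sum u_iu_i'$. Then $C=\bP(X)[c^{-1}]$ is formally smooth.
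\end{lemma}

\begin{proof}
The homology $K_*C$ is even and $K_0C$ is a localization of a polynomial ring. It remains to see that the action is free. Suppose that $g\in G$ fixes a geometric point $\varphi\colon K_0C\to L$, and regard $L$ as an extension of $\kappa$ by means of $\varphi$. Then $g$ acts trivially on $\kappa$, so $g$ is an automorphism of $\Gamma$ and acts on $E(L)$. Both $\widetilde\varphi$ and $g\widetilde\varphi g^{-1}$ are maps of $\bT$-algebras lifting $\varphi$, so they agree by Theorem~\ref{thm:cofree}. Since $c$ is a unit and $\pi_0E(L)$ is local, one of the $u_i$ maps to a generator of $\pi_2E(L)$. This generator is fixed by $g$.

Choose a maximal subfield $F$ of the division algebra $\mathrm{End}(\Gamma)[1/p]$ which contains $g$. The action of $\mathcal O_F$ makes $\Gamma_L$ a formal $\mathcal O_F$-module of height one. It lifts to a Lubin--Tate formal $\mathcal O_F$-module \cite{LT65} over a complete discrete valuation ring $\mathcal O\supset\mathcal O_F$ with residue field $L$. The classifying map $\pi_0E(L)\to\mathcal O$ is fixed by $g$, and $g$ acts on the cotangent line $\pi_2E(L)\otimes_{\pi_0E(L)}\mathcal O$ by the scalar $g^{\pm1}\in\mathcal O_F$. As it fixes a generator, $g=1$.
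\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:presentation}]
Write $\Lambda=\Lambda_0\otimes_{k_0}k$, with $k_0\subset k$ a finite field and $\Lambda_0$ smooth over $k_0$. Then $K_0B$ is a filtered colimit of finite \'etale $\Lambda_0$-algebras. Choose $b_1,\dots,b_d\in\pi_0B$ lifting generators of the ring $\Lambda_0$.

\smallskip\noindent\emph{Step 1: generators.}
By Lemma~\ref{lem:descent}, $E_2B$ is an equivariant summand of some $(E_0B)^r$. This gives classes $u_i\in\pi_2B$ and $u_i'\in\pi_{-2}B$ with $\sum u_iu_i'=1$. Let $t_0,t_1,\dots$ be a sequence running through all of $k$. Using Teichm\"uller lifts in $E_0B$, put
\[
y=\sum_{j\geq0}p^j[t_j]\in\pi_0B .
\]
Let $X$ have one sphere for each of the classes $u_i$, $u_i'$, $b_i$ and $y$. Lemma~\ref{lem:base} gives a formally smooth algebra $C=\bP(X)[c^{-1}]$ with a map to $B$.

We claim that the image $S$ of $K_0C\to K_0B$ is everything. It contains $\Lambda_0$, and $\Lambda$ generates $K_0B$ as a $K_0C$-module by Lemma~\ref{lem:descent}. So $K_0B=S[k]$. Suppose that two geometric points $\varphi,\varphi'\colon K_0B\to L$ agree on $S$. By the uniqueness in Theorem~\ref{thm:cofree}, $\widetilde\varphi$ and $\widetilde\varphi'$ agree on the image of $E_0C$. Evaluating on $y$ gives
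\[
\sum_j p^j[\varphi(t_j)]=\sum_j p^j[\varphi'(t_j)],
\]
so $\varphi=\varphi'$. Now let $k'\subset k$ be a finite field. Every geometric point of $S[k']$ extends to the integral extension $K_0B$. Hence the finite unramified map $\Spec S[k']\to\Spec S$ is injective on geometric points, and so is a closed immersion. Thus $k'\subset S$, which proves the claim.

Let $J$ be the fiber of $C\to B$. Then $K_*J$ is even, and $E_0J$ is the kernel of the surjection $E_0C\to E_0B$.

\smallskip\noindent\emph{Step 2: one relation suffices up to nilpotents.}
The ideal $K_0J$ is countable, and by Lemma~\ref{lem:descent} it is generated by the image of $\pi_0J$. Choose $a_0,a_1,\ldots\in\pi_0J$ whose images generate it, and form $f$ as in Lemma~\ref{lem:one}. Since $\delta$ is natural, $f\in\pi_0J$. Put
\[
Q=E_0C/(f),\qquad\fn=\ker(\varepsilon\colon Q\to E_0B).
\]
Let $\varphi\colon E_0C\to L$ come from a geometric point of $Q/\fm$. Its restriction along the map $E_0\bP(S^0)\to E_0C$ classifying $f$ kills the augmentation ideal. By the uniqueness in Theorem~\ref{thm:cofree}, $\widetilde\varphi(f)=0$. Lemma~\ref{lem:one} shows that $\varphi$ kills all the $a_i$, and hence all of $K_0J$. So the kernel of $Q/\fm\to K_0B$ consists of nilpotent elements.

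\smallskip\noindent\emph{Step 3: an equivariant section.}
We construct a $G$-equivariant map of $E_0$-algebras $\sigma\colon E_0B\to Q$ with $\varepsilon\sigma=\mathrm{id}$.

The map $(Q/\fm)^G\to\Lambda$ is onto by Lemma~\ref{lem:descent}, and its kernel is nil. As $\Lambda_0$ is smooth over $\bF_p$, and in particular finitely presented, the inclusion $\Lambda_0\to\Lambda$ lifts to $(Q/\fm)^G$. This lift extends uniquely over the ind-\'etale extension $K_0B$, to a section $\sigma_1\colon K_0B\to Q/\fm$. By the uniqueness of \'etale lifts, $\sigma_1$ is equivariant and $\kappa$-linear.

Suppose that we have an equivariant section $\sigma_j$ modulo $\fm^j$. The ring $E_0B/\fm^{j+1}$ is flat over $E_0/\fm^{j+1}$, and the cotangent complex of $K_0B$ is projective. So $\sigma_j$ lifts to a section modulo $\fm^{j+1}$, and the lifts form a torsor under
\[
D=\Der_\kappa\big(K_0B,\ \fm^j\fn/\fm^{j+1}\fn\big).
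\]
Both lifts and derivations are determined by their values on $b_1,\dots,b_d$, so $G$ acts on them with open stabilizers. By Lemma~\ref{lem:descent}, $H^1_c(G;D)=0$, so some lift is equivariant. The limit of the $\sigma_j$ is $\sigma$.

\smallskip\noindent\emph{Step 4: finitely many further relations.}
Consider the equivariant $E_0$-linear maps
\begin{equation}\label{eq:defects}
\begin{aligned}
E_0X&\to\fn,& z&\mapsto z-\sigma\varepsilon(z),\\
W&\to\fn,& w&\mapsto\theta_w(\sigma b_i)-\sigma(\theta_wb_i)\qquad(1\leq i\leq d).
\end{aligned}
\end{equation}
By Lemma~\ref{lem:descent}, the module $E_0C\otimes_{E_0}(E_0X\oplus W^d)$ is generated by finitely many invariants, and their images in $\fn^G$ lift to $\pi_0J$. Let $\Sigma$ consist of these lifts and $f$. Replace $Q$ by its quotient $E_0C/(\Sigma)$, and keep the notation $\varepsilon$, $\sigma$ and $\fn$. The ideal $\fn$ is still nil modulo $\fm$, and the maps \eqref{eq:defects} are now zero. To finish the proof we show that $\sigma$ is onto.

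First we check that $\sigma$ commutes with $\Theta$. Fix $j$, and let
\[
S_j=\{\,b\in E_0B:\ \Theta(\sigma b)\equiv(\sigma\otimes1)\Theta(b)\bmod\fm^j\,\}.
\]
By the properties of $\Theta$ recalled above, this is a closed $E_0$-subalgebra. It contains the $b_i$. For any $b$, the difference $\Theta(\sigma b)-(\sigma\otimes1)\Theta(b)$ lies in $\fn\otimes E^0(B\Sigma_p)$, so it is nilpotent modulo $\fm^j$. In a commutative ring where $p$ is nilpotent, two elements with nilpotent difference have the same $p^M$th power for large $M$. Since $\Theta$ is multiplicative, $b^{p^M}\in S_j$ for large $M$.

The image of $S_j$ in $K_0B$ therefore contains $\Lambda_0$ and some $p^M$th power of each element. A finite \'etale $\Lambda_0$-algebra is generated by the $p^M$th powers of any set of generators, so this image is $K_0B$. As $S_j$ is a closed submodule, $S_j=E_0B$. This holds for all $j$, so $\sigma$ commutes with $\Theta$.

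The image of $\sigma$ is the fixed set of $\sigma\varepsilon$. It is thus a closed subalgebra of $Q$, stable under the $\theta_w$. It contains $E_0X$, hence the image of $E_0\bP(X)$, hence also $c^{-1}$. So it is all of $Q$.
\end{proof}

\section{Cotangent modules and cells}\label{sec:cells}

We begin with the ring $\Delta_B$. Let $\Delta=\bigoplus_{r\geq0}\Delta[r]$ be the indecomposables of the free $\bT$-algebra on one generator, where $\Delta[r]$ is the part of weight $p^r$. This is a graded ring under composition. We have $\Delta[0]=E_0$, and each $\Delta[r]$ is a finite free left $E_0$-module \cite{Str98,Rez12}.

Let $B$ be flat and put $S=E_0B$. If $\fa$ is the augmentation ideal of an augmented $\bT$-algebra over $S$, then the formulas for $\Theta$ show that operations preserve $\fa^2$ and are additive on $\fa/\fa^2$. So the indecomposables $S\otimes_{E_0}\Delta$ of the free such algebra form a graded ring, which acts naturally on $\fa/\fa^2$. The action is continuous and compatible with $G$. We define $\Delta_B$ to be the ring of invariants in the $\fm$-adic completion of $S\otimes_{E_0}\Delta$. It acts on each $\Omega_B(C)$. The description of the indecomposables of $B\{P\}$ in Section~\ref{sec:proof} follows by translating the augmentation to zero and writing $P$ as a summand of a free module.

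\begin{thm}[Rezk \cite{Rez12}]\label{thm:rezk}
The ring $\Delta$ is Koszul: the part of degree $r$ of the normalized bar complex $\mathcal B(E_0,\Delta,E_0)$ has homology only in its top dimension $r$. This homology $V_r$ vanishes for $r>n$.
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:koszul}]
Put $S'=E_0B'$ and $\Delta'=S'\otimes_{E_0}\Delta$. The normalized bar complex of $\Delta'$ over $S'$ is the base change on the left of that of $\Delta$ over $E_0$. In each degree the latter is a finite complex of finite free modules, exact except at the top. So $V_r$ is finite free, and $\Delta'$ is Koszul, with homology bimodules $V_r'=S'\otimes_{E_0}V_r$.

The $\Delta'$-module $M=\wO_{B'}(B)=S'\otimes_{E_0B}\wO_B(B)$ is finitely generated projective over $S'$. It therefore has a Koszul resolution \cite[\S4]{Rez12}
\[
0\to\Delta'\otimes_{S'}V_n'\otimes_{S'}M\to\dots\to\Delta'\otimes_{S'}V_0'\otimes_{S'}M\to M\to0 ,
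\]
which is $G$-equivariant by naturality. All terms are flat over $E_0$. So the sequence is exact modulo each $\fm^j$, and its completion is an exact sequence of pro-free modules. By Lemma~\ref{lem:descent} it stays exact on invariants.

The left $S'$-module $V_r'\otimes_{S'}M$ is the base change of the corresponding module for $B'=B$, which is finitely generated projective over $E_0B$. By Lemma~\ref{lem:descent}, the latter is an equivariant summand of a sum of copies of $E_0B$. It thus has the form $E_0B\otimes_{\pi_0B}P_r$, with $P_r$ finitely generated projective. The invariants of the completed $r$th term are then $\Delta_{B'}\otimes_{\pi_0B}P_r$.
\end{proof}

To realize such resolutions by cells we work with simplicial algebras, in the manner of Goerss and Hopkins \cite{GH04}. The simplicial degree provides the connectivity which periodic spectra lack.

\begin{proof}[Proof of Proposition~\ref{prop:cells}]
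We build a simplicial $C$-algebra $C_\bullet$ over $B$, starting from the constant object $C$. At every stage, each $C_m$ will be a free $C$-algebra on finitely many generators of degree zero. Put
\[
J_\bullet=\mathrm{fib}(C_\bullet\to B),\qquad
\widetilde N_\bullet=\ker\big(\wO_B(C_\bullet)\to\wO_B(B)\big),\qquad N_\bullet=\widetilde N_\bullet^G .
\]
The modules $E_0J_m$ and $\widetilde N_m$ are pro-free. Write $H_i(J)$ and $H_i(N)$ for the homology of the simplicial groups $\pi_0J_\bullet$ and $N_\bullet$, and put $\fJ=K_0J_\bullet$. By Lemma~\ref{lem:descent}, the homotopy of each $J_m$ is even. Moreover, for any $s$ and $t$, the complex $\pi_{2t}J_\bullet$ is exact in degrees below $s$ if and only if $\fJ$ is.

\smallskip\noindent\emph{A Hurewicz theorem.}
The universal derivation gives a map $d\colon E_0J_\bullet\to\widetilde N_\bullet$. We claim:
\begin{equation}\label{eq:hurewicz}
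\text{if $s\geq1$ and $H_i(J)=0$ for $i<s$, then $H_i(J)\cong H_i(N)$ for $i\leq s$.}
\end{equation}
Since $C_m$ and $B$ are formally smooth, the reduction of $d$ modulo $\fm$ is the projection $\fJ\to\fJ/\fJ^2$. For the same reason, the cotangent complex of the map of simplicial rings $K_0C_\bullet\to K_0B$ is the suspension of $\fJ/\fJ^2$. The fiber $\fJ$ of this map is $s$-connective with $s\geq1$. By the Hurewicz theorem for the cotangent complex \cite[Prop.~25.3.6.1]{SAG}, the projection $\fJ\to\fJ/\fJ^2$ is bijective on homology in degrees at most $s$, and onto in degree $s+1$. So $\fJ^2$ is exact in degrees at most $s$. Now $d$ is onto, and its kernel is a complex of pro-free modules with reduction $\fJ^2$. Lemma~\ref{lem:descent} gives \eqref{eq:hurewicz}.

\smallskip\noindent\emph{Attaching a cell along a cycle.}
Let $\mathsf S^s$ be the quotient of the $s$-simplex by its boundary, and let $\mathsf D^{s+1}\supset\mathsf S^s$ be the quotient of the $(s+1)$-simplex by its zeroth horn. Regard these pointed simplicial sets as simplicial spectra, levelwise sums of copies of $S^0$. Let $Z_s$ and $M_s$ be the spectra of maps from $\mathsf S^s$ and from $\mathsf D^s$ to $J_\bullet$. Then $Z_0=J_0$, and there are fiber sequences
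\[
Z_{s+1}\to M_{s+1}\to Z_s .
\]
As in the Dold--Kan correspondence, the degeneracies split $M_s$ off $J_s$, and $\pi_*M_s$ is the group of normalized $s$-chains of $\pi_*J_\bullet$. Suppose that $H_i(J)=0$ for $i<s$. Induction along these fiber sequences shows that $\pi_*Z_s$ is the group of normalized $s$-cycles.

A normalized $s$-cycle $z$ of $\pi_0J_\bullet$ thus gives a map $\mathsf S^s\to C_\bullet$, with a nullhomotopy of the composite to $B$. We replace $C_\bullet$ by its levelwise pushout along $\bP(\mathsf S^s)\to\bP(\mathsf D^{s+1})$, which again maps to $B$. We call this attaching a cell of dimension $s+1$ along $z$. It adds finitely many free generators in each simplicial degree, and none in degrees at most $s$. To the normalized complex of $N_\bullet$ it adds one copy of $\Delta_B$, in degree $s+1$, with boundary $dz$. On geometric realizations it is a pushout along $\bP(S^s)\to\bS$.

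\smallskip\noindent\emph{The induction.}
First attach cells along the finitely many relations $\Sigma$. Then $\pi_0$ of the simplicial ring $K_0C_\bullet$ is $K_0B$, so $H_0(J)=0$.

Now let $s\geq1$. Suppose that we have attached finitely many cells, all of dimension at most $s$, and that $H_i(J)=0$ for $i<s$. By \eqref{eq:hurewicz} there is an exact sequence
\[
0\to H_s(N)\to F_s\to\dots\to F_1\to N_0\to0,
\]
where the $F_i$ are finitely generated free and $N_0$ is the kernel in the statement. By the hypothesis on $N_0$ and Schanuel's lemma, $H_s(N)$ is finitely generated. Represent generators by cycles of $\pi_0J_\bullet$, using \eqref{eq:hurewicz}, and attach cells along them. Afterwards $H_s(N)=0$, so $H_s(J)=0$ by \eqref{eq:hurewicz}, and the induction continues.

Once $s$ exceeds the projective dimension of $N_0$, the module $H_s(N)$ is projective. It is stably free, by the hypothesis on the Euler characteristic. At this point we attach cells of dimension $s$ along the zero cycle until $H_s(N)$ is free, and then cells of dimension $s+1$ along a basis. This makes $N_\bullet$ acyclic. By \eqref{eq:hurewicz} and induction, $\pi_0J_\bullet$ is acyclic, and hence so is $\fJ$. Thus $|J_\bullet|$ is $K$-acyclic and $|C_\bullet|\simeq B$. We have used finitely many cells.
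\end{proof}

\section{Applications}\label{sec:apps}

\subsection{Topological automorphic forms}

Let $\Sh$ be one of the Shimura varieties of type $U(1,h-1)$ studied by Behrens and Lawson \cite{BL10}, at a neat level. It is a smooth quasi-projective scheme over $\bZ_p$. It carries a one-dimensional $p$-divisible group of height $h$, which is a universal deformation at each closed point of the special fiber. Hence, for $1\leq n\leq h$, the stratum $\Sh^{[n]}$ where the formal group has height $n$ is smooth over $\bF_p$, of dimension $h-n$. Lurie's theorem provides a sheaf $\mathcal O^{\mathrm{top}}$ of $E_\infty$-rings on the $p$-completion of $\Sh$. Its values on formal affine opens are even, weakly periodic and Landweber exact, and its global sections are $\TAF$ \cite[Ch.~8]{BL10}.

\begin{cor}\label{cor:taf}
Let $1\leq n\leq h$. Then $L_{K(n)}\mathcal O^{\mathrm{top}}(U)$ is finitely presented for every formal affine open $U$. If $\Sh^{[n]}$ is affine, then $L_{K(n)}\TAF$ is finitely presented. This holds for every $n$ when $\Sh$ is projective.
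\end{cor}

\begin{proof}
The first claim is Theorem~\ref{thm:main}. For the second, write $\TAF$ as the finite \v{C}ech limit for a finite affine cover. The groups $K_*\mathcal O^{\mathrm{top}}(U)$ are even. In degree zero they are the sections of a quasi-coherent sheaf on $\Sh^{[n]}$, namely the functions on the $G$-torsor of isomorphisms between $\Gamma$ and the formal group. Since $\Sh^{[n]}$ is affine, the \v{C}ech spectral sequence collapses. So $K_*\TAF$ is even and $\Spec K_0\TAF$ is this torsor, and Theorem~\ref{thm:flat} applies. Finally, the $\Sh^{[n]}$ are the Ekedahl--Oort strata of $\Sh$, and these are affine in the projective case \cite{GK19}.
\end{proof}

\subsection{Higher real $K$-theories and $\tmf$}

We need two formal remarks. First, the codiagonal of $\bP(S^j)\to\bS$ is $\bP(S^{j+1})\to\bS$. So if $C$ is a finite cell algebra, then $C\otimes C\to C$ is a finite composite of cell attachments. It follows that finite cell algebras are closed under finite colimits. Second, if $B$ is finitely presented, then $\Map(B,-)$ is built from the functors $\Omega^{\infty+j}$ by finite limits and retracts. It therefore commutes with any filtered colimit of algebras whose colimit \emph{in spectra} is already $K(n)$-local.

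\begin{prop}\label{prop:galois}
Let $B'$ be as in Theorem~\ref{thm:flat}, with $(K_0B')^G$ of dimension zero. Let $B\to B'$ be a faithful Galois extension of $E_\infty$-rings, in the category of all spectra, with finite group $H$. If $H$ acts freely on the geometric points of $\Spec K_0B'$, then $B$ is a finite cell algebra.
\end{prop}

\begin{proof}
The ring $B=(B')^{hH}$ is $K(n)$-local. Galois descent and the freeness of the action give $K_*B=(K_*B')^H$. So $K_0B$ and $K_0B'$ are both ind-\'etale over $\kappa$, and have no higher Hochschild homology. Hence the maps $\mathrm{THH}(B)\to B$ and $\mathrm{THH}(B')\to B'$ are $K$-equivalences. Therefore $\Map(B,A)$ and $\Map(B',A)$ are discrete for every algebra $A$.

The finite cell algebras $C_\alpha$ over $B$ form a filtered category. Their colimit in spectra is $B$, since any element of $\pi_*B$ can be hit, and any element of the kernel of $\pi_*C_\alpha\to\pi_*B$ can be killed, by attaching a cell. Faithful finite Galois extensions of a filtered colimit of $E_\infty$-rings descend to a finite stage \cite[\S6]{Mat16}. So, after passing to a cofinal system, we have compatible $H$-Galois extensions $C_\alpha\to C_\alpha'$ whose colimit in spectra is $B\to B'$. Each $C_\alpha'$ is a perfect $C_\alpha$-module, and hence is $K(n)$-local.

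By Theorem~\ref{thm:flat} and the second remark above, the identity of $B'$ factors through a map $B'\to C_\alpha'$. After increasing $\alpha$, the class of this map is fixed by $H$. Since the mapping spaces are discrete, we obtain an $H$-equivariant section of $C_\alpha'\to B'$. Taking homotopy fixed points gives maps $i\colon B\to C_\alpha$ and $r\colon C_\alpha\to B$ with $ri\simeq\mathrm{id}$.

We remove the retract by Mather's mapping torus argument \cite{Mat65}. The coequalizer of $ir$ and $\mathrm{id}_{C_\alpha}$ is a finite cell algebra. It is equivalent to the coequalizer of $ri$ and $\mathrm{id}_B$, which is $L_{K(n)}\mathrm{THH}(B)\simeq B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tmf}]
For finite $H\subset G$, the map $E^{hH}\to E$ is a faithful Galois extension in spectra \cite[\S3]{HMS17}. The group $H$ acts freely on $\Spec K_0E$, which is the profinite set $G$ over $\kappa$. So Proposition~\ref{prop:galois} applies.

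For $\tmf$, take $n=2$ and an integer $N\geq3$ prime to $p$. The map $\TMF[1/N]\to\TMF(N)$ is a faithful $GL_2(\bZ/N)$-Galois extension \cite[Thm.~7.6]{MM15}. Its base change to $L_{K(2)}\TMF=L_{K(2)}\tmf$ is the map to $B'=L_{K(2)}\TMF(N)$. The ring $\TMF(N)$ is even, weakly periodic and Landweber exact. Its supersingular locus is finite \'etale over $\bF_p$, because the Hasse invariant has simple zeros. A geometric point of $\Spec K_0B'$ over $\kappa$ is a supersingular curve with a level structure and an isomorphism of its formal group with $\Gamma$. The automorphisms of the curve act faithfully on its formal group, so $GL_2(\bZ/N)$ acts freely on these points. Again Proposition~\ref{prop:galois} applies.
\end{proof}

\subsection{The limits of Theorem~\ref{thm:main}}

Theorem~\ref{thm:main} shows that even $E(\overline{\bF}_p)$ is a finite cell algebra. Some restriction on the size of $\Lambda$ is nevertheless needed.

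\begin{prop}\label{prop:countable}
If $B$ is finitely presented, then $K_*B$ is countable. In particular, $L_{K(n)}E_h$ is not finitely presented for $h>n$, although its locus of height $n$ is regular.
\end{prop}

\begin{proof}
Each $K_*\bP(S^j)$ is countable. The bar construction shows that attaching a cell preserves countability, and so does passing to a retract. On the other hand, $K_0E_h$ contains the uncountable ring $\bF_{p^h}[[u_n,\dots,u_{h-1}]][u_n^{-1}]$.
\end{proof}

Several refinements are not reached by our argument. We do not know whether the retract in Theorem~\ref{thm:main} is ever necessary. The proof of Proposition~\ref{prop:galois} relies on discrete mapping spaces, so it does not treat strata of positive dimension with nontrivial automorphisms; the height one results of \cite{Hop14,Lau04} on $\tmf$ itself are of that kind. Finally, our relations depend on infinitely many choices. It would be interesting to find a presentation of $L_{K(2)}\tmf$ whose relations have a modular meaning.

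\appendix

\section{Free actions of the Morava stabilizer group}\label{sec:descent}

Fix a flat algebra $C$. An \emph{admissible module} is an $E_0C$-module $M$ with a semilinear $G$-action and a complete, separated filtration $M=F^0\supset F^1\supset\cdots$ by $G$-stable submodules. We require that $\fm F^j\subset F^{j+1}$, and that $G$ act on each $M/F^j$ with open stabilizers. Closed $G$-stable submodules, and the quotients by them, are given the induced filtrations. Pro-free modules are given the $\fm$-adic filtration. For example, $E_{2t}Y$ is admissible and pro-free if $Y$ is a $C$-module with $K_*Y$ even.

\begin{lemma}\label{lem:descent}\
\begin{enumerate}
\item If $M$ is admissible, then $H^s_c(G;M)=0$ for $s>0$. The map $M^G\to(M/M')^G$ is onto for every closed $G$-stable submodule $M'$, and $M/F^1$ is generated by the image of $M^G$.
\item A nonnegatively graded complex of admissible pro-free modules is exact in degrees below $s$ after reduction modulo $\fm$ if and only if its complex of invariants is.
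\item An admissible module which is finitely generated projective over $E_0C$, with its $\fm$-adic filtration, is an equivariant summand of some $(E_0C)^r$.
\item If $Y$ is a $K(n)$-local $C$-module with $K_*Y$ even, then $\pi_*Y=(E_*Y)^G$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U\subset G$ be open and normal. Every geometric point of $(K_0C)^U$ lifts to $K_0C$, and $U$ acts transitively on the lifts. So $G/U$ acts freely on these points, and $(K_0C)^U$ is a $G/U$-Galois extension of $(K_0C)^G$. Let $M$ be a semilinear $K_0C$-module with open stabilizers. By Galois descent, $M^U$ is generated by its invariants and has no higher $G/U$-cohomology. Passing to the colimit over $U$, the module $M$ is generated by its invariants and is $G$-acyclic. Now (1) follows by induction along the filtration and passage to the limit, as the towers of invariants are surjective.

Consider a map of admissible pro-free modules. It is onto if and only if it is onto modulo $\fm$. In that case it splits over $E_0$, and its kernel is admissible and pro-free. By (1), the map is onto if and only if it is onto on invariants. Applying this successively to the maps from $(i+1)$-chains to $i$-cycles gives (2).

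For (3), part (1) and Nakayama's lemma give an equivariant surjection $(E_0C)^r\to M$. The induced map $\Hom(M,(E_0C)^r)\to\Hom(M,M)$ is a surjection of admissible pro-free modules. So the identity lifts to an equivariant section.

Finally, since $E_*Y$ is pro-free, the $K(n)$-local $E$-based Adams spectral sequence for $Y$ has $E_2$-term $H^s_c(G;E_tY)$ and converges to $\pi_*Y$ \cite{BH16}. By (1) it is concentrated on the zero line, which proves (4).
\end{proof}

\end{document}
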